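\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\Bbbk}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\Lg}{{}^L\mathfrak{g}}
\newcommand{\Ln}{{}^L\mathfrak{n}}
\newcommand{\hn}{\widehat{\mathfrak{n}}}
\newcommand{\hb}{\widehat{\mathfrak{b}}}
\newcommand{\hN}{\widehat{N}}
\newcommand{\ce}{\check e}
\newcommand{\cf}{\check f}
\newcommand{\Qp}{\mathsf{Q}_+}
\newcommand{\Dp}{\Delta_+^\vee}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathcal{T}}
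\newcommand{\OO}{\mathcal{O}}
\newcommand{\pr}[1]{\langle #1\rangle}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ann}{Ann}

\begin{document}

\title[Opers and integrable modules]{Monodromy-free opers and the shift of argument algebra of a symmetrizable Kac--Moody algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a symmetrizable Kac--Moody algebra. We identify every integrable highest weight $\g$-module with the ring of functions on a scheme of monodromy-free opers for the Langlands dual algebra, and we show that the no-monodromy equations form a regular sequence. The multiplication operators form the shift of argument algebra of $f+\mu$, where $f$ is the principal element of degree $-1$ and $\mu$ is any element of the Cartan subalgebra. For finite-dimensional $\g$ this recovers a theorem of Feigin, Frenkel and Rybnikov. For affine $\g$ and $\mu=0$ it gives the cyclicity and the annihilator that they predicted for integrable modules. We also treat tensor products and generic Verma modules.
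\end{abstract}

\maketitle

\section{Introduction}

For a finite-dimensional simple Lie algebra $\g$ and a regular element $\mu$, the quantum shift of argument algebra $\A_\mu\subset U(\g)$ of \cite{R1,FFTL} is the ring of functions on a space of opers for the Langlands dual algebra $\Lg$. These opers have a regular singularity at $0$ and a pole of order two at $\infty$. Feigin, Frenkel and Rybnikov \cite{FFRy} determined the action of $\A_\mu$ on the irreducible module $V_\la$. Their main result concerns the principal nilpotent $f$. The equations expressing the absence of monodromy form a regular sequence, the $\A_f$-module $V_\la$ is cyclic, and these equations generate its annihilator.

This result was later extended to the homogeneous Gaudin model \cite{R2} and to limits of the algebras $\A_\mu$ \cite{HKRW}. The Frobenius property was studied in \cite{L}, and Hausel \cite{H} related the resulting rings to intersection cohomology. In all these works $\g$ is finite-dimensional.

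The introduction of \cite{FFRy} ends with a prediction for affine Kac--Moody algebras. The shift of argument algebra of a regular nilpotent element should be a commutative algebra of creation operators. It should generate each integrable irreducible module from its highest vector, and the annihilator should be given by no-monodromy conditions on affine opers. Affine opers were introduced in \cite{F1}, and their expected role in affine Gaudin models is described in \cite{FF2,LVY}. We have not found a proof of the prediction in the literature for any infinite-dimensional algebra. The argument of \cite{FFRy} does not carry over. It starts from the center at the critical level, and it uses a dimension count and the socle of a finite-dimensional ring.

We construct the algebra and prove the prediction for every symmetrizable Kac--Moody algebra $\g$. This includes the twisted affine and the indefinite ones. Our opers are
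\begin{equation}\label{global}
\partial_t+p_{-1}-\mu+\frac{x-\la}{t},\qquad x=\sum_{\al\in\Dp}x_\al\ce_\al ,
\end{equation}
where the $\ce_\al$ form a root basis of the positive nilpotent subalgebra of $\Lg$. We identify $\h^*$ with $\h$ by the invariant form.

\medskip
\noindent{\bf Theorem A.} {\em For every dominant integral $\la$ and every $\mu\in\h^*$, the ring $\C[x_\al]$ acts on $V_\la$ by operators that depend polynomially on $\mu$. One of these operators is $f+\mu$. The highest vector is cyclic, and the annihilator of $V_\la$ is generated by the no-monodromy equations for \eqref{global}. For $\mu=0$, the operator $x_\al$ is a creation operator of principal degree $\hgt\al$, and the equations form a regular sequence.}
\medskip

Thus the product formula for the principally specialized character of $V_\la$ is the Hilbert series of a complete intersection. The next statement identifies the operators.

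\medskip
\noindent{\bf Theorem B.} {\em Suppose that $(\mu,\gamma)\ne0$ for every nonempty sum $\gamma$ of simple roots. The conjugation that takes $f+\mu$ to $\mu$ turns the operators of Theorem A into the $Q$-operators of the Gaudin model with twist $\mu$, which include the dynamical Hamiltonians. For real $\mu$ they are diagonalizable with simple spectrum. If $\g$ is finite-dimensional, then for every $\mu\in\h^*$ the algebra of Theorem A is the image of $\A_{f+\mu}$ in $\End V_\la$.}
\medskip

We also obtain a version of Theorem A for tensor products (Theorem \ref{multi}) and for Verma modules of generic highest weight (Theorem \ref{verma}). Other highest weights are not treated. Our operators are constructed on each module, and we do not compare them with the vertex algebra formulas for AKNS integrals of motion discussed in \cite{FF2}.

Several tools are borrowed. The weight function is due to Schechtman and Varchenko \cite{SV}. The transformation \eqref{backlund} is the reproduction procedure of Mukhin and Varchenko \cite{MV}; see also \cite{F1}, and \cite{GM} for a recent use in affine $\mathfrak{sl}_2$. The operators $D_i$ below are modelled on the screening operators of the second kind \cite{F2}, and their classical parts are the screening operators of \cite{FF1}. The reduction of rational functions in Lemma \ref{reduction} is in the spirit of \cite{BV}.

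Section \ref{prelim} sets up opers and the Bethe ansatz. Section \ref{results} states the main theorem and derives Theorems A and B from it. Section \ref{proof} contains the proof.

\section{Preliminaries}\label{prelim}

\subsection{Kac--Moody algebras}
Let $a_{ij}=\pr{\al_j,\al_i^\vee}$ be the Cartan matrix of $\g$, and let $e_i,f_i$ be the Chevalley generators. Write $\n$ for the subalgebra generated by the $f_i$. The invariant form on $\h^*$ satisfies $(\mu,\al_i)=d_i\pr{\mu,\al_i^\vee}$ with rational $d_i>0$. Put
$$e=\sum_i d_ie_i,\qquad f=\sum_i d_if_i,\qquad \Qp=\sum_i\mathbb Z_{\ge0}\al_i .$$
As an operator, $\mu\in\h^*$ acts on vectors of weight $\nu$ by $(\mu,\nu)$. We call $\mu$ \emph{strongly regular} if $(\mu,\gamma)\neq0$ for all nonzero $\gamma\in\Qp$.

The algebra $\Lg$ has Cartan subalgebra $\h^*$ and generators $\ce_i,\cf_i$, with $[\ce_i,\cf_j]=\delta_{ij}\al_i$ and $[h,\ce_i]=\pr{h,\al_i^\vee}\ce_i$. Put $p_{-1}=\sum_i\cf_i$. The subalgebra $\Ln$ generated by the $\ce_i$ has the defining relations $(\ad\ce_i)^{1-a_{ji}}\ce_j=0$ \cite[Theorem 9.11]{K}. Fix a root basis $\{\ce_\al\}_{\al\in\Dp}$ of $\Ln$ containing the $\ce_i$. Thus $\Dp$ is the set of positive roots of $\Lg$ counted with multiplicity, and $\hgt\al=\pr{\rho,\al}$.

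Fix a dominant integral weight $\la$ and put $\la_i=\pr{\la,\al_i^\vee}$. Let $v_\la$ be a highest vector of $V_\la$, and let $S$ be the Shapovalov form with $S(v_\la,v_\la)=1$. A vector of weight $\la-\beta$ has \emph{depth} $\beta$ and \emph{degree} $\hgt\beta$. By \cite[Corollary 10.4, Proposition 10.10]{K},
\begin{equation}\label{kac}
V_\la=U(\n)\Big/\sum_iU(\n)f_i^{\la_i+1},\qquad
\dim_qV_\la=\prod_{\al\in\Dp}\frac{1-q^{\pr{\la+\rho,\al}}}{1-q^{\pr{\rho,\al}}}.
\end{equation}

\subsection{Opers}
For a commutative $\C$-algebra $R$ put $\hn(R)=\prod_\al R\,\ce_\al$, $\hb(R)=(\h^*\otimes R)\oplus\hn(R)$ and $\hN(R)=\exp\hn(R)$. For $u(t)$ with values in $\h^*$, write $\nabla_u=\partial_t+p_{-1}+u$ and $u_i=\pr{u,\al_i^\vee}$. A computation in $\mathfrak{sl}_2$ gives
\begin{equation}\label{backlund}
e^{(r'/r)\ce_i}\,\nabla_u\,e^{-(r'/r)\ce_i}=\nabla_{u+\al_ir'/r}\qquad\text{if }r''+u_ir'=0 .
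\end{equation}

Consider first an operator $\partial_t+\sum_i\phi_i(t)\cf_i+c(t)$ with $\phi_i\in R[[t]]$ and $c\in\hb(R[[t]])$. For $\eta\in\hN(R)$ there is a unique $g\in\hN(R[[t]])$ with $g(0)=\eta$ such that conjugation by $g^{-1}$ replaces $c$ by a series with values in $\h^*$. Indeed, the condition says that $g^{-1}g'$ is minus the $\hn$-component of $\Ad(g^{-1})(\sum\phi_i\cf_i+c)$, and this is solved order by order. We call $g$ the \emph{frame through $\eta$}.

Next consider an oper with a regular singularity,
\begin{equation}\label{oper}
\nabla=\partial_t+p_{-1}+\frac{x-\la}{t}+b(t),\qquad x\in\hn(R),\quad b\in\hb(R[[t]]).
\end{equation}
A \emph{frame} of $\nabla$ is an element $g\in\hN(R[[t]])$ such that $g^{-1}\nabla g=\nabla_u$ for some $u$. We call $\nabla$ \emph{monodromy-free} if it has a frame. In that case
$$t^{-\la}\nabla_ut^{\la}=\partial_t+\sum_it^{\la_i}\cf_i+(u+\la/t)$$
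is regular, which is the condition used in \cite{FFRy}. Let $\tilde g_\eta$ be the frame of this regular operator through $\eta$. Then $g_\eta=g\,t^\la\tilde g_\eta t^{-\la}$ is again a frame of $\nabla$. Write $g_\eta^{-1}\nabla g_\eta=\nabla_u$, and let $\psi_i=t^{\la_i}(1+O(t))$ solve $\psi_i'=-u_i\psi_i$. By \eqref{backlund} and uniqueness,
\begin{equation}\label{changeframe}
g_{\eta\exp(-c\ce_i)}=g_\eta\,e^{-(r'/r)\ce_i},\qquad r=1+c\int_0^t\psi_i .
\end{equation}

Let $b_{\al,k}$ be the coefficient of $t^k\ce_\al$ in $b$, and put $b_{\al,-1}=x_\al$. Give $b_{\al,k}$ the degree $\hgt\al+k+1$. The Cartan components of $b$ are graded in the same way, with height $0$. Let $\B=\C[b]$ be the graded ring of polynomials in all coefficients of $b$.

\begin{Lemma}\label{equations}
There are homogeneous polynomials $P_\al(x,b)$, $\al\in\Dp$, of degree $\pr{\la+\rho,\al}$, such that $\nabla$ is monodromy-free if and only if they all vanish. In that case the frames of $\nabla$ are exactly the $g_\eta$. The Hilbert series of $\widetilde R_\la=\B[x]/(P_\al)$ is $\dim_q\B\cdot\dim_qV_\la$.
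\end{Lemma}

\begin{proof}
Write $g=\exp\sum n_{\al,k}t^k\ce_\al$ and give $n_{\al,k}$ the degree $\hgt\al+k$. The coefficient of $t^{k-1}\ce_\al$ in $g^{-1}\nabla g$ is homogeneous of this degree. It equals
$$(k-\pr{\la,\al})n_{\al,k}+b_{\al,k-1}$$
plus a linear combination of the $n_{\al',k-1}$ and a polynomial in variables of lower degree. Order the equations by degree and then by $k$. Call $(\al,k)$ resonant if $k=\pr{\la,\al}$. The non-resonant equations determine $g$ from its resonant coefficients. Set these coefficients to zero, and let $P_\al$ be the resonant equations that remain.

If all $P_\al$ vanish, we obtain a frame. Conversely, let $g$ be a frame. The resonant coefficient of $g_\eta$ with index $\al$ is $(\log\eta)_\al$ plus a polynomial in the $(\log\eta)_{\al'}$ with $\pr{\la+\rho,\al'}<\pr{\la+\rho,\al}$. So every system of resonant coefficients, in particular the zero system, occurs for exactly one $\eta$. This proves the first two assertions.

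Finally, $P_\al$ is the sum of $b_{\al,\pr{\la,\al}-1}$ and a polynomial in earlier variables. Hence $\widetilde R_\la$ is a polynomial ring in the other variables, and \eqref{kac} gives its Hilbert series.
\end{proof}

The ring of functions on the monodromy-free opers \eqref{global} is
$$R_\la=\C[x,\mu]/(P_\al(x,-\mu)),$$
where $\mu$ has degree one. We write $R_\la(\mu)$ for its fibre at a given $\mu$.

\subsection{Bethe ansatz}\label{bethe}
Fix $\beta\in\Qp$ and put $n=\hgt\beta$. Choose \emph{colours} $i_1,\dots,i_n$ with $\sum_a\al_{i_a}=\beta$, and let $S_\beta\subset S_n$ be the group that preserves them. A \emph{potential} is a polynomial $\chi(t)$ with values in $\h^*$. Put $\Lambda_i=(\la,\al_i)$, $B_{ij}=(\al_i,\al_j)$ and
$$\Phi_a=\frac{\Lambda_{i_a}}{t_a}-\sum_{b\ne a}\frac{B_{i_ai_b}}{t_a-t_b}+(\chi(t_a),\al_{i_a}).$$
A \emph{solution} is a tuple $\bt$ of distinct nonzero numbers at which all $\Phi_a$ vanish. For any $\bt$ put $Q_i=\prod_{i_a=i}(t-t_a)$ and
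\begin{equation}\label{miura}
u=-\frac\la t-\chi+\sum_i\al_i\frac{Q_i'}{Q_i},\qquad
\psi_i=t^{\la_i}e^{\int\chi_i}\prod_jQ_j^{-a_{ij}},
\end{equation}
where $\chi_i=\pr{\chi,\al_i^\vee}$. Then $\psi_i'=-u_i\psi_i$. The equation $\Phi_a=0$ says that $\psi_{i_a}$ has no residue at $t_a$. Equivalently, conjugation by $\exp(-\ce_{i_a}/(t-t_a))$ makes $\nabla_u$ regular at $t_a$.

Call an $\hN$-valued function $g$ \emph{adapted} to $\bt$ if $g\exp(\ce_{i_a}/(t-t_a))$ is regular at $t_a$ for each $a$, and $g$ is regular elsewhere. By partial fractions and induction on the height, there is a unique rational adapted $g$ with $g(\infty)=1$. For a solution, $g\nabla_ug^{-1}$ is an oper \eqref{oper} with frame $g$, and $-b$ is the polynomial part of $\Ad(g)\chi$. If $\chi=\mu$ is constant, this oper has the form \eqref{global}, and we denote it by $\nabla(\bt)$.

The weight function of \cite{SV}, and its sum over subsets, are
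$$\omega(\bt)=\sum_{w\in S_n}\frac{f_{i_{w1}}\cdots f_{i_{wn}}}{(t_{w1}-t_{w2})\cdots(t_{w(n-1)}-t_{wn})\,t_{wn}},\qquad
\Xi(\bt)=\sum_{I\subset\{1,\dots,n\}}\omega(\bt_I)v_\la ,$$
where $\omega(\bt_\emptyset)=1$. By \cite{SV} (see also \cite{FFRe}),
$$e\,\omega(\bt)v_\la=\sum_a\bigl(\Phi_a-(\chi(t_a),\al_{i_a})\bigr)\,\omega(\bt\setminus t_a)v_\la .$$
Apply this to each $\bt_I$ and sum. For $\chi=\mu$ we obtain
\begin{equation}\label{eXi}
(e+\mu)\,\Xi(\bt)=(\mu,\la-\beta)\,\Xi(\bt)+\sum_I\Bigl(\sum_{a\notin I}\Phi_a\Bigr)\omega(\bt_I)v_\la .
\end{equation}

\subsection{$Q$-operators}\label{Qop}
Here we regard the symmetric matrix $B$, the vector $\Lambda$ and $\mu$ as free parameters. We take
$$\chi=\mu+\delta(t),\qquad \delta(t)=\sum_{k=0}^l\delta_kt^k,$$
where the coordinates of the $\delta_k\in\h^*$ are formal variables. Put $K=\C[[\delta]]$ and
$$\mathcal K=\C[B,\Lambda,\mu,(\mu,\gamma)^{-1}:0<\gamma\le\beta][[\delta]].$$

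Put $t_0=0$. For a forest $\Gamma$ on the vertices $0,\dots,n$, let $\phi_\Gamma$ be the product of the fractions $1/(t_a-t_b)$ over its edges, oriented in any way. Let $\LL$ be the span of the functions $p(\bt)\phi_\Gamma$ with $p$ a polynomial. Let $\T$ be the span of the $\phi_\Gamma$ with $\Gamma$ a spanning tree. By partial fractions, $\T$ is spanned by the $n!$ fractions that occur in $\omega$.

Call the parameters \emph{good} if they are real and $B_{ij}<0$, $\Lambda_i>0$, $(\mu,\al_i)<0$. Good parameters are Zariski dense. For such parameters and $\delta=0$, the $\Phi_a$ are the partial derivatives of a function that is strictly concave on each of the $n!$ chambers $0<t_{wn}<\dots<t_{w1}$. This function tends to $-\infty$ at the boundary of the chamber and at infinity. So each chamber contains one nondegenerate solution, and it deforms to a solution over $K$. We call these the \emph{positive solutions}.

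\begin{Lemma}\label{reduction}
We have $\dim\T=n!$. There is a unique linear map $\LL\to\T\otimes\mathcal K$, $\phi\mapsto[\phi]$, such that $\phi$ and $[\phi]$ agree at the positive solutions for all good parameters.
\end{Lemma}

\begin{proof}
Let $p$ be homogeneous. Then $p\phi_\Gamma$ has degree at least $-n$, with equality only if it lies in $\T$. Suppose that $\Gamma$ has a component $I$ not containing $0$, and put $\gamma=\sum_{a\in I}\al_{i_a}$. The terms internal to $I$ cancel in $\sum_{a\in I}\Phi_a$. Hence $p\phi_\Gamma\sum_{a\in I}\Phi_a$ is the sum of $(\mu,\gamma)p\phi_\Gamma$, elements of $\LL$ of lower degree, and an element of $\delta\LL$.

If $\Gamma$ is a spanning tree and $\deg p>0$, write a factor $t_a$ of each monomial as a sum of edge differences. This reduces us to the previous case without changing the degree. Induction on the degree and on the order in $\delta$ now produces $[\phi]$.

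Polynomials take arbitrary values at the positive solutions. So evaluation $\T\otimes K\to K^{n!}$ is surjective, and therefore bijective. This gives the dimension and the uniqueness.
\end{proof}

The rule $p[\phi]=[p\phi]$ makes $\T\otimes\mathcal K$ a module over $\C[\bt]$. We shall use the following consequence of uniqueness several times. If an element of $\LL$, with coefficients depending on the parameters, vanishes at all positive solutions, then its class is zero. In particular, a polynomial that vanishes there acts by zero. These identities persist when the parameters are specialized. We write $J_\beta$ for the free $K$-module $\T\otimes K$ obtained from the actual $B$ and $\Lambda$ and a strongly regular $\mu$.

Now put $\delta=0$. Let $\widetilde M_\beta$ be the component of depth $\beta$ in the free algebra on the $f_i$. The map $\xi\mapsto\xi(\omega(\bt))$ identifies its dual with $\T^{S_\beta}$. So symmetric polynomials act on $\widetilde M_\beta$ by transposition, and we call these operators the \emph{$Q$-operators}. The free algebra is a Verma module for the Kac--Moody algebra without Serre relations. Its quotient by the radical of the contravariant form is the irreducible module.

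\begin{Lemma}\label{selfadjoint}
The $Q$-operators are self-adjoint for the contravariant form, so they act on the weight spaces of every irreducible highest weight $\g$-module. There the polynomial $-\sum_a\pr{\al_{i_a},h}t_a$, $h\in\h$, acts as the dynamical Hamiltonian
$$T_h=\sum_{\al>0}\frac{\pr{\al,h}}{(\mu,\al)}\sum_kf_\al^ke_\al^k ,$$
where $e_\al^k$ and $f_\al^k$ are dual bases of $\g_\al$ and $\g_{-\al}$.
\end{Lemma}

\begin{proof}
For good parameters, the vectors $\omega(\bt)$ attached to the $S_\beta$-orbits of positive solutions form an eigenbasis. Give an edge $\{0,a\}$ the weight $\Lambda_{i_a}$ and an edge $\{a,b\}$ the weight $-B_{i_ai_b}$. Let $a_\Gamma$ be the product of the weights of the edges of $\Gamma$. By \cite{SV} (see \cite[Sections 4.1 and 5]{V}), the pairing of $\omega(\bt)$ with $\omega(\bt')$ is a constant times the symmetrization in $\bt'$ of
$$\sum_{\Gamma\text{ a spanning tree}}a_\Gamma\phi_\Gamma(\bt)\phi_\Gamma(\bt')
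=\det\sum_{E}\frac{a_E\,\ell_E\otimes\ell_E}{\ell_E(\bt)\ell_E(\bt')} .$$
Here $E$ runs over all edges, $\ell_E$ is the corresponding difference of coordinates, and the equality is the Cauchy--Binet formula. The matrix on the right sends $\bt-\bt'$ to $(\Phi_a(\bt')-\Phi_a(\bt))_a=0$. So the eigenbasis is orthogonal. Self-adjointness follows for good parameters, and then for all parameters.

In \cite[Sections 4 and 7]{FMTV}, the operator $T_h$ is lifted to an operator on $\widetilde M_\beta$ that is polynomial in $B$ and $\Lambda$. It is proved there that the hypergeometric integrals of $\omega$ satisfy the dynamical equations $\kappa\,\partial_hF=T_hF$, the derivative being taken in $\mu$. Integrate over a chamber and let $\kappa\to0$. Laplace's method shows that $\omega(\bt)$ is an eigenvector with eigenvalue $-\sum_a\pr{\al_{i_a},h}t_a$ for each positive solution. Again the identity extends to all parameters.
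\end{proof}

\section{Main results}\label{results}

\subsection{Statement of the main theorem}

\begin{Theorem}\label{main}
There is a graded $\C[\mu]$-linear map $V_\la\otimes\C[\mu]\to R_\la$, $v\mapsto\Psi_v$, with $\Psi_{v_\la}=1$ and the following properties.
\begin{enumerate}
\item The map $\Psi$ is an isomorphism, and the $P_\al(x,0)$ form a regular sequence in $\C[x]$.
\item For every solution $\bt$ with constant potential, $\Psi_v(\nabla(\bt))=S(v,\Xi(\bt))$.
\item Let $\mu$ be strongly regular and $\beta\in\Qp$. There is a homomorphism $R_\la(\mu)\to\C[\bt]^{S_\beta}/\Ann[1]$, the annihilator being taken in $J_\beta/\delta J_\beta$, under which
$$\sum_id_ix_i\mapsto-(\mu,\beta),\qquad \Psi_v\cdot[1]=[S(v,\Xi)] .$$
\end{enumerate}
\end{Theorem}

Here $x_i$ is the coefficient of $\ce_i$ in $x$.

\subsection{Corollaries}
For each $\mu$, let $a\in\C[x]$ act on $V_\la$ by the rule $\Psi_{av}=a\Psi_v$.

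\begin{Corollary}\label{corA}
Theorem A holds for this action, and $f+\mu$ acts as $(\mu,\la)+\sum_id_ix_i$. The joint eigenspaces in the full dual of $V_\la$ are one-dimensional. They are in bijection with the monodromy-free opers \eqref{global}.
\end{Corollary}

\begin{proof}
Only the formula for $f+\mu$ does not follow at once from Theorem \ref{main}(1). We may assume that $\mu$ is strongly regular. Put $j_\beta(v)=[S(v,\Xi)]\in J_\beta/\delta J_\beta$. By Theorem \ref{main}(3), $j_\beta(av)=a\,j_\beta(v)$.

The components of the last sum in \eqref{eXi} lie in $\LL$ and vanish at solutions, so their classes are zero. Hence
\begin{equation}\label{jbeta}
j_\beta((f+\mu)v)=(\mu,\la-\beta)\,j_\beta(v).
\end{equation}
The element $(\mu,\la)+\sum d_ix_i$ acts on $j_\beta(v)$ by the same scalar. The map $j_\beta$ kills vectors of depth $\gamma\not\le\beta$ and is injective on vectors of depth $\beta$. So the maps $j_\beta$ are jointly injective, and the formula follows.
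\end{proof}

For strongly regular $\mu$, let $n_\mu$ be the unique element of the pro-unipotent group of $\n$ with $n_\mu(f+\mu)n_\mu^{-1}=\mu$. Write $(n_\mu v)_\beta$ for the component of depth $\beta$ in $n_\mu v$.

\begin{Corollary}\label{corB}
Let $\mu$ be strongly regular. The operators $n_\mu an_\mu^{-1}$, $a\in\C[x]$, preserve the weight spaces of $V_\la$. On each weight space they give exactly the algebra of $Q$-operators. If all $(\mu,\al_i)$ are real, they are diagonalizable with simple joint spectrum on $V_\la$.
\end{Corollary}

\begin{proof}
We claim that $j_\beta(v)=S((n_\mu v)_\beta,\omega(\bt)v_\la)$. Both sides satisfy \eqref{jbeta}, and they agree unless the depth of $v$ is some $\gamma<\beta$. Since $(\mu,\beta-\gamma)\ne0$, equation \eqref{jbeta} determines the remaining values recursively. This proves the claim.

By Theorem \ref{main}(3) and Lemma \ref{selfadjoint}, it follows that $(n_\mu av)_\beta=q\,(n_\mu v)_\beta$ for a $Q$-operator $q$ independent of $v$. The map $n_\mu$ sends $V_\la$ onto any finite sum of weight spaces, after projection. So such a sum is a cyclic module. A commutative algebra with a cyclic vector is maximal commutative, so all $Q$-operators occur.

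For real $\mu$, real polynomials give operators that are symmetric for $S$. This form is positive definite on the real form of $V_\la$ \cite[Theorem 11.7]{K}. A cyclic semisimple module over a commutative algebra has simple spectrum.
\end{proof}

\begin{Corollary}\label{corC}
If $\g$ is finite-dimensional, then $\C[x]$ and $\A_{f+\mu}$ have the same image in $\End V_\la$ for every $\mu\in\h^*$.
\end{Corollary}

\begin{proof}
For generic highest weight, the radical of the contravariant form is the kernel of the map from the free algebra to $U(\n)$. So the $Q$-operators act on all Verma modules $M_\la$, polynomially in $\la$.

The part of $T_h$ linear in $\la$ is triangular in a PBW basis. Its diagonal entry at $\prod f_\al^{k_\al}$ is $\sum_\al k_\al(\la,\al)\pr{\al,h}/(\mu,\al)$. So $T_h$ has simple spectrum on a given weight space of $M_\la$ when $\la,\mu,h$ are generic. The commutative algebra $\A_\mu$ contains $T_h$ \cite{FFTL}. It therefore commutes with the $Q$-operators for generic $\la$ and $\mu$, hence for all $\la$ and all strongly regular $\mu$.

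By Corollary \ref{corB}, $\A_{f+\mu}=n_\mu^{-1}\A_\mu n_\mu$ commutes with $\C[x]$ on $V_\la$. By continuity this holds for every $\mu$. Since $f+\mu$ is regular, $\A_{f+\mu}$ has a cyclic vector \cite{FFRy}. Both algebras are therefore maximal commutative, and they coincide.
\end{proof}

Together with Lemma \ref{selfadjoint}, these corollaries prove Theorems A and B. The next two statements are proved in Section \ref{further}.

\begin{Theorem}\label{multi}
Let $z_1,\dots,z_N$ be distinct, let $\la^{(1)},\dots,\la^{(N)}$ be dominant integral, and let $\mu\in\h^*$. Let $R$ be the ring of functions on the opers
$$\partial_t+p_{-1}-\mu+\sum_k\frac{x^{(k)}-\la^{(k)}}{t-z_k}$$
that are monodromy-free at every $z_k$. There is a linear isomorphism $\Psi:\bigotimes_kV_{\la^{(k)}}\to R$ that sends the product of highest vectors to $1$. It satisfies Theorem \ref{main}(2) for the $N$-point Bethe equations and weight function.
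\end{Theorem}

\begin{Theorem}\label{verma}
For $\la\in\h^*$ outside a countable union of hypersurfaces, there is a graded isomorphism $M_\la\otimes\C[\mu]\to\C[x,\mu]$. It carries $f+\mu$ to multiplication by $(\mu,\la)+\sum_id_ix_i$.
\end{Theorem}

\subsection{Plan of the proof}
The components of $\Xi(\bt)$ are sums over subsets of the Bethe roots. If we move the point $0$ in the weight function to a variable point $s$, they become rational functions of $s$ with poles at the $t_a$. We construct polynomial functions of an oper and a frame that have the same poles. They are the solutions of a system of differential equations on $\hN$. The system is compatible because the Serre relations of $\g$ imply those of $\Lg$ for certain screening operators. Setting $s=0$ gives $\Psi$, and no Bethe roots enter its definition.

To prove that $\Psi$ is bijective, we let the regular part $b$ of the oper vary. By Lemma \ref{equations}, it is enough to show that the $\Psi_v$ are independent over $\B$ in $\widetilde R_\la$. We test this in the modules $J_\beta$. The formal potential $\delta$ keeps the Bethe roots apart. Together with gauge transformations, it also moves $b$ in every direction.

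\section{Proof of the main theorem}\label{proof}

\subsection{The case of $\mathfrak{sl}_2$}
Take $d_1=1$ and regard $\la$ and $\mu$ as the numbers $\pr{\la,\al^\vee}$ and $\pr{\mu,\al^\vee}$. The oper \eqref{global} corresponds to the equation $tQ''-(\la+\mu t)Q'=xQ$. The Taylor coefficients of $Q$ satisfy
$$(k+1)(k-\la)q_{k+1}=(x+k\mu)q_k .$$
So the no-monodromy equation is $x(x+\mu)\cdots(x+\la\mu)=0$. For a solution, $\Xi=\sum_k(-1)^k(q_k/q_0)f^kv_\la$. This gives
$$\Psi_{f^kv_\la}=x(x+\mu)\cdots(x+(k-1)\mu),$$
and these polynomials, for $0\le k\le\la$, form a basis of $R_\la$ over $\C[\mu]$. The rest of this section treats arbitrary $\g$ and does not use this example.

\subsection{Screening operators}
Let $\n$ act on the graded dual $U(\n)^*$ by $(a\xi)(w)=\xi(wa)$. By \eqref{kac}, the form $S$ identifies $V_\la$ with the space of $\xi$ satisfying $f_i^{\la_i+1}\xi=0$ for all $i$. Let $z\n[z]$ act by zero, and induce from $\n[z]$ to $\n[z,z^{-1}]$. Write $a[m]=a\otimes z^m$ and $a(z)=\sum a[m]z^{-m-1}$. The induced module is graded by depth, and $f_i[m]$ lowers the depth by $\al_i$. Let $\M$ be its quotient by the components of depth outside $\Qp$.

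The modes of $f_i(z)$ commute, and on each vector only finitely many powers of $f_i(z)$ are nonzero. So the field
$$L_i(z)=\log(1+f_i(z))=\sum_mL_{i,m}z^{-m-1}$$
is well defined. Let $L_i^+(z)$ be its part with $m\ge0$, and let $L_i^-(z)$ be the rest. For power series $\phi$ and $r$ with $r(0)=1$, put
$$L_i[\phi]=\Res\phi(z)L_i(z)\,dz,\qquad G_i(r)=\exp L_i[r'/r].$$
Then $G_i$ is multiplicative in $r$, and
\begin{equation}\label{Gsimple}
G_i(1-z/y)=e^{-L_i^+(y)},\qquad 1+f_i(y)=e^{L_i^-(y)}e^{L_i^+(y)} .
\end{equation}

Let $\pi$ be the ring of polynomial functions of $u\in\h^*[[z]]$. Put $\psi_i(z)=\exp(-\int_0^zu_i)$. Write $\partial_w$ for the derivative in the direction $w(z)$. We regard $\pi\otimes\M$ as a space of $\M$-valued functions of $u$, and define
$$D_i=\partial_{\al_i\psi_i}-L_i[\psi_i].$$
Differentiation in $c$ shows that
\begin{equation}\label{expD}
(e^{cD_i}F)(u)=G_i(r)^{-1}F(u+\al_ir'/r),\qquad r=1+c\int_0^z\psi_i .
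\end{equation}
Here one uses that the shift of $u$ replaces $\psi_j$ by $\psi_jr^{-a_{ji}}$, and that $\partial_c(r'/r)=\psi_ir^{-2}$.

\begin{Proposition}\label{serre}
For $i\ne j$ we have $(\ad D_i)^{1-a_{ji}}D_j=0$.
\end{Proposition}

\begin{proof}
Put $m=-a_{ji}$. We show that $e^{cD_i}D_je^{-cD_i}$ is a polynomial in $c$ of degree at most $m$. With $r$ as in \eqref{expD}, put
$$Y=\int_0^z\psi_jr^m,\qquad W=-a_{ij}\Bigl(Y-r\int_0^z\psi_jr^{m-1}\Bigr).$$
Both have degree at most $m$ in $c$; note that $W=0$ if $m=0$.

At the point $u+\al_ir'/r$, the series $1-c\int_0^z\psi_i$ equals $1/r$, and $\al_j\psi_j$ equals $\al_jY'$. The derivative of $\log(1-c\int_0^z\psi_i)$ in that direction is $-a_{ij}\,r\int_0^zY(1/r)'$, which is $W$. So \eqref{expD} gives
$$e^{cD_i}D_je^{-cD_i}=\partial_{\al_jY'+\al_iW'}-L_i[W']-\Res\psi_jr^m\,G_i(r)^{-1}L_j(z)G_i(r)\,dz .$$
It remains to treat the last term.

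The module $\M$ is a module over the affine vertex algebra of $\n$, which we complete with respect to weight. The field $L_j(z)$ corresponds to the state $A=\log(1+f_j[-1])|0\rangle$. By the commutator formula for vertex operators, $G_i(r)^{-1}L_j(z)G_i(r)$ is the field of $G_i(r_z)^{-1}A$, where $r_z(w)=r(z+w)/r(z)$.

Each weight component of $G_i(\varrho)^{-1}A$ is a polynomial in the coefficients of the series $\varrho\in1+w\C[[w]]$. We claim that it has total degree at most $m$. Take $\varrho=\prod_k(1-w/y_k)$ with many factors. By \eqref{Gsimple},
$$G_i(\varrho)^{-1}A=e^{-\sum_kL_i^-(y_k)}\prod_k(1+f_i(y_k))A .$$
The relation $(\ad f_j)^{m+1}f_i=0$ in $\g$ implies that $f_i[p]f_j[-1]^k|0\rangle=0$ for $p\ge m$ and all $k$. So the right side has a pole of order at most $m$ in each $y_k$. A symmetric polynomial of degree at most $m$ in each variable $1/y_k$ has total degree at most $m$ in the elementary symmetric functions. This proves the claim.

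It follows that $r(z)^mG_i(r_z)^{-1}A$ is a homogeneous polynomial of degree $m$ in $r(z)$ and its derivatives. It thus has degree at most $m$ in $c$.
\end{proof}

Let $\pr{\,\cdot\,}$ be the functional on $\M$ that vanishes on $z^{-1}\n[z^{-1}]\M$ and equals $\xi(1)$ on $\xi\in U(\n)^*$. It is supported in depth zero. The correlators $\pr{a_1(w_1)\cdots a_k(w_k)A}$ are rational functions, independent of the order of the fields. They satisfy the Ward identity
\begin{multline}\label{ward}
\pr{a_1(w_1)\cdots a_k(w_k)A}=\sum_{p\ge2}\frac{\pr{a_2(w_2)\cdots[a_1,a_p](w_p)\cdots a_k(w_k)A}}{w_1-w_p}\\
+\sum_{m\ge0}\frac{\pr{a_2(w_2)\cdots a_k(w_k)\,a_1[m]A}}{w_1^{m+1}} .
\end{multline}
For a coloured tuple $\bt$ of distinct points put
$$\Xi_s(A)=\sum_I\Bigl\langle\prod_{a\in I}f_{i_a}(t_a-s)\,A\Bigr\rangle .$$

\begin{Lemma}\label{correlator}
The function $\Xi_s(A)$ is rational in $s$, has poles only at the $t_a$, and tends to $\pr A$ as $s\to\infty$. If $\xi=S(v,\cdot)$, then $\Xi_0(\xi)=S(v,\Xi(\bt))$. For $i=i_a$, the function $\Xi_s(e^{-L_i^+(t_a-s)}A)$ is regular at $s=t_a$.
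\end{Lemma}

\begin{proof}
By \eqref{ward}, a correlator with $I\ne\emptyset$ is a combination of products of fractions $1/(t_a-t_b)$ and $1/(t_a-s)$. Each product has at least one factor of the second kind. This gives the first assertion. The function $\xi(\omega(\bt))$ has the residues prescribed by \eqref{ward} and vanishes at infinity in each variable. This gives the second.

Let $\Xi'_s$ be formed from $\bt\setminus t_a$, and put $y=t_a-s$. Expansion in $y$ gives $\Xi_s(A')=\Xi'_s((1+f_i(y))A')$ for every $A'$. By \eqref{Gsimple}, the function in the last assertion expands as $\Xi'_s(e^{L_i^-(y)}A)$. As a rational function of $s$ and $y$, it therefore has no pole along $y=0$. Its other poles involve the points $t_b$ with $b\neq a$, and they do not pass through $(s,y)=(t_a,0)$.
\end{proof}

\subsection{Construction of $\Psi$}\label{construction}
Let $\nabla$ be a monodromy-free oper \eqref{oper} over a ring $R$, with $b\in\hb(R[t])$. Fix also an element $g_\infty\in\hN(R[[s^{-1}]])$ with $g_\infty(\infty)=1$.

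Substitute $t=s+z$. Then $\nabla$ is regular in $z$, with coefficients in $R[s^{\pm1}]$. Its frame through $\eta\in\hN$ gives a series $u(z)$, and hence a homomorphism
$$\pi\to Z:=R[s^{\pm1}]\otimes\C[\hN].$$
Let $X_i$ be the vector field on $\hN$ that generates $\eta\mapsto\eta\exp(-c\ce_i)$. By \eqref{backlund}, $X_i$ acts on the image of $\pi$ as $\partial_{\al_i\psi_i}$.

\begin{Proposition}\label{theta}
There is a unique $\pi$-linear map $\Theta:\pi\otimes\M\to Z$ such that $X_i\Theta=\Theta D_i$ for all $i$ and, for every $A\in\M$,
\begin{enumerate}
\item[(a)] $\Theta(A)(g(s))\in R[[s]]$ for every frame $g$ of $\nabla$;
\item[(b)] $\Theta(A)(g_\infty(s))\in\pr A+s^{-1}R[[s^{-1}]]$.
\end{enumerate}
It commutes with extension of scalars. If $\xi\in V_\la\subset U(\n)^*$, then $\Theta(\xi)(g(s))|_{s=0}$ does not depend on the frame $g$.
\end{Proposition}

\begin{proof}
We use induction on the depth of $A$. In depth zero, $\Theta(A)=\pr A$. In general we must solve $X_i\Theta(A)=c_i$, where $c_i=-\Theta(L_i[\psi_i]A)$ is already known.

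Let $\ce_i$ act by $X_i$. This identifies $\C[\hN]$ with the graded dual of $U(\Ln)$, and the equations prescribe the values of $\Theta(A)$ on each left ideal $U(\Ln)\ce_i$. They are solvable if $\sum_kS_k(X)c_k=0$ for every Serre relation $\sum_kS_k\ce_k$. By induction this sum is $\Theta(\sum_kS_k(D)D_kA)$, which vanishes by Proposition \ref{serre}. So a solution exists, and it is unique up to adding an element of $R[s^{\pm1}]$. Condition (a) for one frame fixes the negative powers of $s$ in this element, and (b) fixes the others.

Now let the frame $g_\eta$ vary, and let $X_i^\eta$ be the vector field $X_i$ in the variable $\eta$. By \eqref{changeframe},
\begin{equation}\label{vary}
X_i^\eta\bigl(\Theta(A)(g_\eta(s))\bigr)=-\Theta\bigl(L_i[\psi_i(s+z)]A\bigr)(g_\eta(s)),
\end{equation}
where $\psi_i(t)\in t^{\la_i}(R\otimes\C[\hN])[[t]]$ is the series from \eqref{changeframe}. The right side is regular at $s=0$ by induction. So the polar part of $\Theta(A)(g_\eta(s))$ does not depend on $\eta$. By Lemma \ref{equations}, (a) holds for all frames, also after extension of scalars.

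If $\xi\in V_\la$, then $f_i[0]^{\la_i+1}\xi=0$. Hence $L_i(z)\xi$ has a pole of order at most $\la_i$, and $L_i[\psi_i(z)]\xi=0$. For $A=\xi$, the right side of \eqref{vary} therefore vanishes at $s=0$.
\end{proof}

For $v\in V_\la$ and $\xi=S(v,\cdot)$, denote the value at $s=0$ by $\Psi_v(\nabla,g_\infty)\in R$.

Suppose that $b=-\mu$ is constant. By induction $\Theta(A)\in R[s^{-1}]\otimes\C[\hN]$, and (b) involves only the value at $s=\infty$, $\eta=1$. So $g_\infty$ plays no role. The universal oper over $R_\la$ thus defines elements $\Psi_v\in R_\la$, with $\Psi_{v_\la}=1$.

Give $s$ degree $-1$, and grade $\C[\hN]$ by height. Grade $\M$ so that $\xi$ of depth $\gamma$ has degree $\hgt\gamma$ and $f_i[m]$ has degree $-m-1$. Every step of the construction is then homogeneous, so $\Psi$ preserves degrees.

\begin{Proposition}\label{onshell}
Let $\bt$ be a solution with any potential, over a field containing $\C$. Let $g$ be adapted to $\bt$ with $g(\infty)=1$. Then $\Psi_v(g\nabla_ug^{-1},g)=S(v,\Xi(\bt))$.
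\end{Proposition}

\begin{proof}
We show by induction on the depth that the rational function
$$\varepsilon(A)=\Theta(A)(g(s))-\Xi_s(A)$$
is zero. By (a), (b) and Lemma \ref{correlator}, it vanishes at infinity and has poles only at the $t_a$.

Let $i=i_a$. Since $\psi_i$ has no residue at $t_a$, it has a local primitive $r$ with a simple pole. Then $g\,e^{-(r'/r)\ce_i}$ is regular at $t_a$. Put $r_s(z)=r(s+z)/r(s)$. Integrating $X_i\Theta=\Theta D_i$ by means of \eqref{expD}, we get
$$\Theta\bigl(G_i(r_s)^{-1}A\bigr)(g(s))=\Theta(A)\bigl(g(s)\,e^{-(r'/r)(s)\ce_i}\bigr).$$
The right side is regular at $s=t_a$. Moreover, $G_i(r_s)^{-1}$ is the product of $e^{-L_i^+(t_a-s)}$ and an operator regular at $s=t_a$. By Lemma \ref{correlator}, $\Xi_s(G_i(r_s)^{-1}A)$ is regular there too.

Now $G_i(r_s)^{-1}A-A$ is a sum of vectors of smaller depth. So $\varepsilon(A)=\varepsilon(G_i(r_s)^{-1}A)$ is regular at $t_a$. Hence $\varepsilon(A)=0$.
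\end{proof}

This proves part (2) of Theorem \ref{main}.

\subsection{Generic potentials}\label{generic}
Fix $\beta$ and a strongly regular $\mu$, and take $l=\deg\delta$ sufficiently large. Write $J=J_\beta$. Let $\kk$ be an algebraic closure of the fraction field of $K$. Then $J\otimes\kk$ is a finite-dimensional module over $\kk[\bt]$. Its support may contain tuples with repeated or zero coordinates. We show that the classes we need vanish at such points.

For a polynomial $p$ with $p(0)=0$, the sum $\sum_ap(t_a)\Phi_a$ is a polynomial in $\bt$. By Section \ref{Qop} it acts by zero, for all $B$ and $\Lambda$. At a point of the support, let $\gamma_y$ be the sum of the $\al_{i_a}$ with $t_a=y$. Prescribing the values and first derivatives of $p$ at these points $y$ gives two facts. First,
\begin{equation}\label{resonance}
\sum_{a<b,\ t_a=t_b=y}B_{i_ai_b}=\begin{cases}0,&y\ne0,\\ \sum_{t_a=0}\Lambda_{i_a},&y=0.\end{cases}
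\end{equation}
Second, for $y\neq0$ with $\gamma_y\ne0$,
\begin{equation}\label{translation}
(\chi(y),\gamma_y)\ \text{is a given rational function of the points }y .
\end{equation}
The same holds for the support of $J/\delta J$.

Put $\nu_0=\la$ and $\nu_y=0$ for $y\ne0$. For the actual $B$ and $\Lambda$, equation \eqref{resonance} says that $\gamma=\gamma_y$ satisfies
\begin{equation}\label{casimir}
(\nu_y+\rho-\gamma,\nu_y+\rho-\gamma)=(\nu_y+\rho,\nu_y+\rho).
\end{equation}
If $\gamma=\sum k_i\al_i$, this reads $\sum k_id_i(\pr{\gamma-2\nu_y,\al_i^\vee}-2)=0$. So every nonzero solution $\gamma\in\Qp$ of \eqref{casimir} has
\begin{equation}\label{pole}
\pr{\gamma-\nu_y,\al_i^\vee}\ge2\qquad\text{for some }i .
\end{equation}
The left side of \eqref{pole} is the order of the pole of $\psi_i$ at $y$.

Fix a colour $i$. Call an index $b$ \emph{passive} if $b=0$ or $i_b\ne i$. Put $m_0=\la_i$, and $m_b=-a_{i,i_b}$ for the other passive $b$. Let $Y(t)=\prod(t-t_b)$ and $\Delta=\prod_{b<b'}(t_b-t_{b'})$, with products over passive indices. An $S_\beta$-invariant $\phi\in\LL$ has no poles on the diagonals of colour $i$. It can therefore be written as
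$$\phi=\frac{F}{\Delta\prod_{i_a=i}Y(t_a)}$$
with $F$ a polynomial. Call $\phi$ \emph{integrable} if, for every $i$ and every passive $b$, the polynomial $F$ vanishes whenever $m_b+1$ variables of colour $i$ equal $t_b$.

The functions $S(v,\Xi)$, including the constant $1$, are integrable. Indeed, by \eqref{ward} the relevant multiple residue inserts $(\ad f_i)^{m_b+1}f_{i_b}=0$ or $f_i^{\la_i+1}\xi=0$ in the correlator.

\begin{Lemma}\label{fertile}
If $\phi$ is integrable, then at each point of the support of $[\phi]\in J\otimes\kk$ all residues of all $\psi_i$ vanish.
\end{Lemma}

\begin{proof}
Fix $i$. Let $\mathcal Z$ be the set of complex pairs $(\bt,\chi)$, with arbitrary $\bt\in\C^n$, for which $\psi_i$ has no residues. For each pattern of coincidences among the $t_a$, it is given by polynomial equations. It is also closed in the usual topology, since residues are contour integrals. So $\mathcal Z$ is Zariski closed, and its $\kk$-points have the same description. It suffices to prove that $p^{n!}[\phi]=0$ for every polynomial $p$ vanishing on $\mathcal Z$.

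This identity is polynomial in $B$ and $\Lambda$ at each order in $\delta$. We may therefore keep $\Lambda_i$ and the $i$th row and column of $B$, and give the other entries generic complex values. By \eqref{resonance}, the passive coordinates, including $t_0$, are then distinct at every point of the support of $J\otimes\kk$. So $\Delta$ is invertible on this module.

At a positive solution, the Bethe equations of colour $i$ say that a certain polynomial is divisible by $Q_i$. The remainder therefore acts by zero for all parameters. For the present parameters this gives
\begin{equation}\label{ode}
YQ_i''-Y\Bigl(\chi_i+\sum_b\frac{m_b}{t-t_b}\Bigr)Q_i'+HQ_i=0
\end{equation}
in $\End(J)[t]$, where $H$ is the polynomial given by the division.

Fix a passive $b$, and let $q_k$ be the Taylor coefficients of $Q_i$ at $t_b$. The exponents of \eqref{ode} at $t_b$ are $0$ and $m_b+1$. The Frobenius recursion shows that $q_1,\dots,q_{m_b}$ are multiples of $q_0$, and that $o_bq_0=0$. Here $o_b$ is the obstruction to having two power series solutions. By integrability, $F$ lies in the ideal $(q_0,\dots,q_{m_b})$, so $o_bF$ acts by zero.

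By partial fractions, $\phi_0=\Delta^k/\prod_{i_a=i}Y(t_a)$ lies in $\LL$ for large $k$. Then $\Delta^{k+1}[\phi]=F[\phi_0]$, and therefore $o_b[\phi]=0$. So all $o_b$ vanish at every point of the support of $[\phi]$. At such a point, all local solutions of \eqref{ode} are power series. One of them is $Q_i\int\psi_i$, so $\psi_i$ has no residues. Hence $p$ vanishes on the support of $[\phi]$. As $\dim J\otimes\kk=n!$, we get $p^{n!}[\phi]=0$.
\end{proof}

\begin{Proposition}\label{support}
If $\phi$ is integrable, then each point $\bt$ of the support of $[\phi]\in J\otimes\kk$ is a solution. The maximal ideal of $\bt$ kills the summand of $J\otimes\kk$ at $\bt$. On that summand, $[\phi']=\phi'(\bt)[1]$ for all $\phi'\in\LL$.
\end{Proposition}

\begin{proof}
Let $y_1,\dots,y_p$ be the distinct nonzero coordinates of $\bt$. We count conditions on the jets of $\chi$ at these points and at $0$. For large $l$, these jets are independent linear functions of $\chi$.

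Suppose that $\gamma_y\ne0$. Choose $i$ as in \eqref{pole}, and let $k\ge2$ be the order of the pole of $\psi_i$ at $y$. By Lemma \ref{fertile}, $\chi_i^{(k-2)}(y)$ is a given function of the lower derivatives of $\chi_i$ at $y$ and of $y_1,\dots,y_p$. If $y\ne0$, we also have \eqref{translation}. These two conditions are independent unless $k=2$ and $\gamma_y$ is proportional to $\al_i$. In that case $\gamma_y=\al_i$, by \eqref{casimir}.

So if $\bt$ has repeated or zero coordinates, $\chi$ satisfies at least $p+1$ independent conditions depending on $p$ parameters. It then lies in a proper subvariety defined over $\C$. This is impossible, because the coordinates of $\chi=\mu+\delta$ are algebraically independent.

Let $\Pi$ be the product of all $t_a-t_b$, $0\le a<b\le n$. We have shown that $\Pi(\bt)\ne0$. The polynomials $\Pi\Phi_a$ act by zero, so $\bt$ is a solution. The variety of all pairs consisting of a potential and a solution is smooth, since the equations can be solved for $\chi$. It has the same dimension as the space of potentials. Its fibre over the generic potential is therefore finite and reduced. Hence the $\Pi\Phi_a$ generate the maximal ideal locally at $\bt$. Finally, $\Pi\phi'$ is a polynomial, and $\Pi[\phi']=\Pi\phi'\cdot[1]$.
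\end{proof}

Let $J'\subset J$ be the submodule generated over $K[\bt]^{S_\beta}$ by the classes of integrable functions. Let $\CC$ be the image of $K[\bt]^{S_\beta}$ in $\End J'$. It is finite and torsion-free over $K$. By Proposition \ref{support}, the $K$-homomorphisms $\sigma:\CC\to\kk$ separate the elements of $\CC$. Each of them is evaluation at a solution $\bt^\sigma$. Moreover, for $c\in\CC$ and integrable $\phi$,
\begin{equation}\label{test}
\sigma(c)=\phi(\bt^\sigma)\ \text{ for all }\sigma\quad\Longrightarrow\quad c\,[1]=[\phi].
\end{equation}

\subsection{An oper over the ring $\CC$}
The $Q_i$ are monic polynomials over $\CC$, and \eqref{miura} defines $\nabla_u$. Their roots may collide modulo $\delta$. We must show that the associated oper is nevertheless defined over $\CC$.

\begin{Proposition}\label{integral}
There are a monic $D\in\CC[t]$ and an element $g\in\hN(\CC[t,D^{-1}])$ with $g(\infty)=1$ and the following properties. For every $\sigma$, the function $\sigma(g)$ is adapted to $\bt^\sigma$. The operator $\nabla=g\nabla_ug^{-1}$ is a monodromy-free oper \eqref{oper} over $\CC$, and $-b$ is the polynomial part of $\Ad(g)\chi$.
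\end{Proposition}

\begin{proof}
We may replace $\CC$ by one of its local factors. This is a complete local ring with maximal ideal $\mathfrak m$ and residue field $\C$. Let $y\in\C$ be $0$ or a root of some $Q_j$ modulo $\mathfrak m$, and put $\OO_y=\CC[[t-y]]$.

A series in $\OO_y$ that is nonzero modulo $\mathfrak m$ is a unit times a Weierstrass polynomial. Its \emph{zeros} under $\sigma$ are the roots of that polynomial in $\kk$. Elements of $\OO_y$ can be expanded at these zeros, since each zero generates a complete local ring over $\sigma(\CC)$.

For a tuple $(Q_j)$ of such series, define $u$ and $\psi_j$ by \eqref{miura}. Put $\gamma=\sum k_j\al_j$, where $k_j$ is the order of $Q_j$ at $y$ modulo $\mathfrak m$. Call the tuple \emph{admissible} if $\gamma$ satisfies \eqref{casimir} and, for each $\sigma$, the zeros of the $Q_j$ are simple, distinct and nonzero, and the $\psi_j$ have no residues there. The original tuple is admissible.

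We claim that for every admissible tuple there is a finite product $g^{(y)}$ of transformations \eqref{backlund} with two properties. It conjugates $\nabla_u$ to the operator of a tuple of units, and under each $\sigma$ it is adapted to the zeros of $(Q_j)$. We use induction on $\hgt\gamma$. For $\gamma=0$ take $g^{(y)}=1$.

Otherwise choose $i$ as in \eqref{pole}, and let $k\ge2$ be the order of the pole of $\psi_i$ modulo $\mathfrak m$. Let $q$ be the Weierstrass polynomial of $Q_i$. Write $\psi_i=h+p/q^2$ with $h\in\OO_y$ and $\deg p<2\deg q$. Under each $\sigma$, the fraction $p/q^2$ is the derivative of a proper fraction with denominator $q$. Expand in powers of $(t-y)^{-1}$ and integrate term by term. Since the $\sigma$ separate $\CC$, this shows that the same holds over $\CC$.

So $\psi_i$ has a primitive $r$ with $\widetilde Q_i=rQ_i\in\OO_y$. Modulo $\mathfrak m$, the function $r$ has a pole of order $k-1$. Replacing $Q_i$ by $\widetilde Q_i$ therefore replaces $\gamma$ by $\gamma-(k-1)\al_i$. This reflects $\nu_y+\rho-\gamma$ in $\al_i$, so \eqref{casimir} is preserved.

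Add a generic complex constant to $r$. Then, for every $\sigma$, the zeros of $\widetilde Q_i$ avoid $0$ and the old zeros. They are simple, because $r'=\psi_i$ does not vanish there. The new $\psi_i$ is $-(1/r)'$, so it has no residues. For $j\ne i$, the new $\psi_j$ is $\psi_jr^{-a_{ji}}$. It has no residues either, because $r'$ vanishes at the zeros of $Q_j$ whenever $a_{ji}\ne0$. So the new tuple is admissible.

Let $\tilde g$ be the product given by induction for the new tuple, and put $g^{(y)}=\tilde g\,e^{(r'/r)\ce_i}$. At a zero of $Q_i$, the last factor has the required pole. At a zero of $\widetilde Q_i$, the poles of the two factors cancel. At a zero $t_b$ of $Q_j$ with $j\ne i$, the function $r'/r$ vanishes to order $-a_{ij}$. The relation $(\ad\ce_j)^{1-a_{ij}}\ce_i=0$ then shows that $\Ad(e^{-\ce_j/(t-t_b)})\bigl((r'/r)\ce_i\bigr)$ is regular at $t_b$. So $g^{(y)}$ is adapted, and the claim is proved.

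Let $D$ be the product of all Weierstrass polynomials that have occurred, for all $y$. By Weierstrass division and induction on the height, there is $g\in\hN(\CC[t,D^{-1}])$ with $g(\infty)=1$ and $g\,(g^{(y)})^{-1}\in\hN(\OO_y)$ for all $y$. Each $\sigma(g)$ is adapted. Near each $y$, the operator $g\nabla_ug^{-1}$ is conjugate under $\hN(\OO_y)$ to the operator of a tuple of units. So it has the form \eqref{oper} with polynomial $b$, and $g\,(g^{(0)})^{-1}$ is a frame. The formula for $b$ follows by expansion at infinity.
\end{proof}

By Proposition \ref{onshell} and \eqref{test},
\begin{equation}\label{key}
\Psi_v(\nabla,g)\cdot[1]=[S(v,\Xi)]\qquad\text{in }J .
\end{equation}
Modulo $\delta$ we have $b=-\mu$. So $\nabla$ defines a homomorphism $R_\la(\mu)\to\CC/\delta\CC$, and it takes $\Psi_v$ to $\Psi_v(\nabla,g)$.

Still modulo $\delta$, write $g=\exp(g_1/t+\cdots)$. The coefficient of $1/t$ in $\nabla$ gives
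$$x=\beta+[g_1,p_{-1}-\mu].$$
The Cartan component of this equation shows that the $\ce_i$-component of $g_1$ is $-\beta_i$, where $\beta=\sum\beta_i\al_i$. Now pair the equation with $p_{-1}$, using the invariant form on $\Lg$, for which $(\ce_i,\cf_i)=d_i$. We get $\sum d_ix_i=-(\mu,\beta)$. This proves part (3) of Theorem \ref{main}.

\subsection{Bijectivity}
Let $v$ run over a weight basis of $V_\la$. Lift each $\Psi_v$ to a homogeneous polynomial in $x$ and $\mu$. Regard it as an element of $\widetilde R_\la$ by identifying $-\mu$ with the Cartan component of $b(0)$.

\begin{Proposition}\label{independent}
These elements of $\widetilde R_\la$ are linearly independent over $\B$.
\end{Proposition}

\begin{proof}
Suppose that $\sum_vc_v(b)\Psi_v=0$ is a nontrivial homogeneous relation of degree $d$. Fix a strongly regular $\mu$. Let $k$ be the least order of vanishing of the $c_v$ at the point $b=-\mu$. Let $c_v^0$ be the term of order $k$ in the Taylor expansion of $c_v$ there. Choose $\beta$ of least height such that $c_v^0\ne0$ for some $v$ of depth $\beta$. Form $J$, $\CC$ and $\nabla$ for this $\beta$, with $l\ge d$.

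For $0\le j\le l$, let $\epsilon_j$ be a linear combination of the $\ce_\al$ with $\hgt\al\le d$, whose coefficients are new formal variables. Conjugate $\nabla$ by $\exp\sum_j\epsilon_jt^j$. The result is a monodromy-free oper over $\CC[[\epsilon]]$, so it defines a homomorphism $\widetilde R_\la\to\CC[[\epsilon]]$.

Let $\mathfrak a$ be the ideal generated by $\delta$ and $\epsilon$. Modulo $\mathfrak a^2$, the coefficient of $t^j$ in $b+\mu$ is
$$-\delta_j+[\epsilon_j,p_{-1}-\mu]+\cdots,$$
where the dots are linear over $\CC$ in the $\delta_{j'}$ and $\epsilon_{j'}$ with $j'>j$. We have $\pr{\mu,\al}\ne0$ for all $\al\in\Dp$. So $(\delta_j,\epsilon_j)\mapsto-\delta_j+[\epsilon_j,p_{-1}-\mu]$ is a bijection onto the elements of height at most $d$ in $\hb$.

Let $b'$ denote the coefficients of $b+\mu$ with $j\le l$ and height at most $d$. They include all variables occurring in the $c_v$. To first order, they are obtained from $(\delta,\epsilon)$ by a block triangular matrix over $\CC$ with constant invertible diagonal blocks. Lift the entries of this matrix to symmetric polynomials, so that they act on all of $J$. Then the associated graded module of $J[[\epsilon]]$ for the $\mathfrak a$-adic filtration is
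$$(J/\delta J)[\delta,\epsilon]=(J/\delta J)[b'].$$

Apply the relation to $[1]$. By \eqref{key}, its term of order $k$ is
$$\sum_vc_v^0(b')\,[S(v,\Xi)]=0 .$$
If the depth of $v$ is not $\le\beta$, then $S(v,\Xi)=0$. If it is less than $\beta$, then $c_v^0=0$. For $v$ of depth $\beta$, the functions $S(v,\Xi)=S(v,\omega(\bt)v_\la)$ are linearly independent elements of $\T=J/\delta J$. So all $c_v^0$ with $v$ of depth $\beta$ vanish, contrary to the choice of $\beta$.
\end{proof}

The $\Psi_v$ thus span a free $\B$-submodule of $\widetilde R_\la$ with Hilbert series $\dim_q\B\cdot\dim_qV_\la$. By Lemma \ref{equations}, it is all of $\widetilde R_\la$. Setting $b=-\mu$, we find that the $\Psi_v$ form a basis of $R_\la$ over $\C[\mu]$.

In particular, by \eqref{kac}, the Hilbert series of $R_\la(0)$ is that of $\C[x]$ multiplied by $\prod_\al(1-q^{\deg P_\al})$. A sequence of homogeneous elements of positive degree with this property is regular. This completes the proof of Theorem \ref{main}. \qed

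\subsection{Several points and Verma modules}\label{further}

\begin{proof}[Proof of Theorem \ref{multi}]
We repeat Section \ref{construction}, moving all marked points together. Let $\M_N$ be the tensor product of $N$ copies of the induced module, divided by the components of total depth outside $\Qp$. Let $\pr{\,\cdot\,}$ be the functional that equals $\prod\xi_k(1)$ on $\bigotimes\xi_k$ and is invariant under the $\n$-valued rational functions with poles at the $z_k$ and a zero at $\infty$. It does not change when the $z_k$ are translated together. Define $\Xi_s$ with the $k$th factor placed at $z_k+s$. The Ward identity \eqref{ward} now has one last sum for each $k$, and Lemma \ref{correlator} holds at each of the $N$ points.

The operators $D_i^{(k)}$ on $\pi^{\otimes N}\otimes\M_N$ commute for different $k$. So they satisfy the defining relations of $\Ln^{\oplus N}$. By induction on the total depth, we can therefore solve the equations $X_i^{(k)}\Theta=\Theta D_i^{(k)}$ with
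$$\Theta(A)\in R[s,(s+z_k-z_j)^{-1}:1\le j,k\le N]\otimes\C[\hN^N].$$
At each step the solution is unique up to a function of $s$. We fix this function by condition (b) and by regularity at every point $s_0=z_j-z_k$. Regularity is tested on frames of the oper at the $N$ points $z_1+s_0,\dots,z_N+s_0$.

Formula \eqref{vary} holds at each of these points, with $\la$ replaced by $0$ where the oper is regular. As before, it shows that the choice of frames is immaterial, and that for $A\in\bigotimes V_{\la^{(k)}}$ the value at $s=0$ is independent of the frames. This value defines $\Psi$. The proof of Proposition \ref{onshell} applies, with \eqref{backlund} used at each point $z_k+s$ that meets a Bethe root.

It remains to prove bijectivity. Replace $z_k$ by $\kappa z_k$, where $\kappa^{-1}$ is a variable of degree one, and regard $\mu$ as a variable. All expansions and partial fraction decompositions above have coefficients polynomial in $\kappa^{-1}$, and the construction is homogeneous. Now reduce modulo $\kappa^{-1}$ and the fractions $(s+\kappa z_k-\kappa z_j)^{-m}$ with $k\ne j$ and $m\ge1$. The functional $\pr{\,\cdot\,}$, the equations and the normalization become those of $N$ independent one-point problems. By uniqueness, $\Theta(\bigotimes A_k)$ becomes $\prod\Theta(A_k)$.

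Set $\kappa=1$ and filter $R$ by the degree in $x$. We conclude that the leading term of $\Psi_{v_1\otimes\dots\otimes v_N}$ is $\prod_k\Psi_{v_k}(x^{(k)})|_{\mu=0}$. The leading terms of the equations at $z_k$ are the one-point equations in $x^{(k)}$ with $b=0$. By Theorem \ref{main}, these form a regular sequence. So $\operatorname{gr}R=\bigotimes_kR_{\la^{(k)}}(0)$, and the leading terms of the $\Psi_v$ form a basis of this ring.
\end{proof}

\begin{proof}[Proof of Theorem \ref{verma}]
Fix $d$, and let $\la$ be dominant integral with all $\la_i\ge d$. In degrees at most $d$ there are no resonances and no equations, and $V_\la=M_\la$. In these degrees the construction of $\Psi$ uses only the frame coefficients $n_{\al,k}$ of degree at most $d$, which are rational functions of $\la$. So $\Psi$ is given there by a square matrix that is rational in $\la$ and polynomial in $\mu$. By homogeneity its determinant does not depend on $\mu$, and by Theorem \ref{main} it is nonzero. Exclude the zeros of these determinants and the poles of the matrices, for all $d$. The formula for $f+\mu$ follows from Corollary \ref{corA}, since the weights used above are Zariski dense.
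\end{proof}

\end{document}
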